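\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\ssl}{\mathfrak{sl}}
\newcommand{\asl}{\widehat{\mathfrak{sl}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\bpi}{\bar{\pi}}
\newcommand{\hotimes}{\mathbin{\widehat{\otimes}}}
\newcommand{\Wf}{W^{\mathrm{fin}}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\ww}{\mathsf{w}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}

\theoremstyle{definition}
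\newtheorem{theorem}{Theorem}[section]
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The branching rule for affine Macdonald polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a branching rule for the affine Macdonald polynomials of Etingof and Kirillov~Jr. in every rank and at every level. The trace of the $U_v(\asl_n)$-intertwiner which defines them is an explicit infinite product times a sum of Macdonald's branching coefficients over periodic Gelfand-Tsetlin patterns. This identifies the trace with Shiraishi's non-stationary Ruijsenaars function. We deduce the affine denominator and evaluation conjectures of Etingof-Kirillov~Jr. and Rains-Sun-Varchenko, the bispectral and Poincar\'e duality conjectures of Shiraishi, and the eigenvalue equation conjectured by Langmann-Noumi-Shiraishi.
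\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Etingof and Kirillov~Jr. showed in \cite{EK1} that Macdonald polynomials are ratios of traces of intertwiners for the quantum group of $\gl_n$. Sun evaluated these traces in \cite{Sun1} and reduced them to Macdonald's branching rule, a sum of explicit products over Gelfand-Tsetlin patterns. The same traces make sense for the quantum affine algebra, and their ratios are the affine Macdonald polynomials of \cite{EK2}. Much less is known about these. Product formulas for their denominator and their principal specialization were proposed in \cite{EK2} and made precise by Rains, Sun, and Varchenko in \cite{RSV}, who proved them for $n = 2$ and $t = q^2$.

In this paper we extend the branching rule to the affine traces, for all $n$ and for both integrable modules and Verma modules. The resulting sum is the non-stationary Ruijsenaars function of \cite{Shi}, where an identity of this kind was predicted up to an unknown normalization. We determine the normalization, and we use the identity to settle several conjectures on each side of it.

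We first introduce the two sides, then state the results and compare them with the literature.

\subsection{Macdonald's branching coefficients}

We write $(x; q)_j = \prod_{l = 0}^{j - 1}(1 - q^l x)$, $(x; q) = (x; q)_\infty$, and $(x; p, \kappa) = \prod_{j, l \geq 0}(1 - p^j \kappa^l x)$. Consider rows of variables $u = (u_a)_{a \leq l}$ and $u' = (u'_a)_{a \leq l + 1}$, finite or infinite to the left. Suppose that $u_a' = q^{\theta_a} u_a$ for $a \leq l$, where the $\theta_a \in \ZZ_{\geq 0}$ are almost all zero. Set
\begin{equation} \label{eq:psi}
\psi(u, u') = \prod_{a \leq b \leq l} \frac{(t u_a / u_b; q)_{\theta_a}}{(q u_a / u_b; q)_{\theta_a}} \, \frac{(q u_a / t u'_{b + 1}; q)_{\theta_a}}{(u_a / u'_{b + 1}; q)_{\theta_a}}.
\end{equation}
For interlacing $\mu \prec \lambda$, the values $u_a = q^{\mu_a} t^{-a}$ and $u'_a = q^{\lambda_a} t^{-a}$ give the coefficient $\psi_{\lambda/\mu}(q, t)$ in the branching rule \cite[VI.7]{Mac}
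\[
P_\lambda(x_1, \ldots, x_n; q, t) = \sum_{\mu \prec \lambda} \psi_{\lambda/\mu}(q, t) P_\mu(x_1, \ldots, x_{n - 1}; q, t) x_n^{|\lambda| - |\mu|}.
\]

\subsection{The quantum affine algebra}

Fix $n \geq 2$. Let $\alpha_i$ for $i \in \ZZ/n\ZZ$ be the simple roots of $\asl_n$, let $Q \supset Q_+$ be the root lattice and its positive cone, and let $\delta = \sum_i \alpha_i$. For $\gamma = \sum_i \gamma_i \alpha_i$ we have $\hgt \gamma = \sum_i \gamma_i = (\rho, \gamma)$. Let $R$ be the multiset of sums $\alpha_a + \cdots + \alpha_l$ with $1 \leq a \leq n$ and $l \geq a$. It contains each positive real root once and each $r \delta$ exactly $n$ times, whereas $\mult(r\delta) = n - 1$. We use variables $y = (y_i)$ and $z = (z_i)$ indexed by $\ZZ/n\ZZ$ and set
\[
y^\gamma = \prod_i y_i^{\gamma_i}, \qquad p = y^\delta, \qquad \kappa = z^\delta, \qquad \dd(y) = \prod_{\alpha > 0} (1 - y^\alpha)^{\mult(\alpha)}.
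\]

Let $U = U_v(\asl_n)$ have Chevalley generators $E_i, F_i, K_i^{\pm 1}$ and coproduct
\[
\Delta(E_i) = E_i \otimes 1 + K_i \otimes E_i, \qquad \Delta(F_i) = F_i \otimes K_i^{-1} + 1 \otimes F_i, \qquad \Delta(K_i) = K_i \otimes K_i.
\]
Put $[a] = (v^a - v^{-a})/(v - v^{-1})$. Let $W$ be the module with basis $\{w_\gamma\}_{\gamma \in Q}$ and action
\[
K_i w_\gamma = v^{(\alpha_i, \gamma)} w_\gamma, \qquad E_i w_\gamma = [m + \gamma_{i + 1} - \gamma_i] w_{\gamma + \alpha_i}, \qquad F_i w_\gamma = [m + \gamma_i - \gamma_{i - 1}] w_{\gamma - \alpha_i}.
\]
Here $m$ is either a non-negative integer or generic, the latter meaning that $v^m$ is an independent variable. For integral $m$, the $w_\gamma$ with $m + \gamma_i - \gamma_{i - 1} \geq 0$ for all $i$ span a submodule $\Wf$, the loop module of $\Sym^{nm} \CC^n$. Throughout,
\[
q = v^2, \qquad k = m + 1, \qquad t = q^k.
\]

\subsection{Affine Macdonald polynomials}

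Let $X$ be a module with highest weight $\mu$, and let $X[\beta]$ be its subspace of weight $\mu - \beta$. We consider intertwiners $\Phi = \sum_\gamma \Phi_\gamma \otimes w_\gamma: X \to X \hotimes W$ with $\Phi_\gamma X[\beta] \subset X[\beta + \gamma]$. Such an intertwiner is \emph{normalized} if $\Phi_0$ fixes the highest weight vector. Its trace is
\[
\Tr \Phi = \sum_{\beta \in Q_+} y^\beta \Tr|_{X[\beta]} \Phi_0.
\]
Thus $y^\beta$ stands for $e^{-\beta}$, and we omit the prefactor $e^\mu$.

A generic Verma module $M_\mu$ has a unique normalized intertwiner. We denote its trace by $\Psi(y, z)$, where $z^\beta = q^{(\mu + \rho, \beta)}$. For integral $m$ and dominant integral $\lambda$, the irreducible module $L_{\lambda + m\rho}$ has a unique normalized intertwiner with values in $\Wf$ by \cite{EK2}. We denote its trace by $\chi_\lambda$. The \emph{affine Macdonald polynomial} is $J_\lambda = \chi_\lambda / \chi_0$.

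\subsection{Periodic Gelfand-Tsetlin patterns}

A \emph{periodic pattern} is an array $d = (d^l_a)$ of non-negative integers, indexed by integers $a \leq l$, such that
\[
d^l_a \geq d^{l + 1}_a, \qquad d^{l + n}_{a + n} = d^l_a, \qquad d^l_a = 0 \text{ for $l - a \gg 0$}.
\]
Let $|d^l| = \sum_a d^l_a$. Choose $\zeta_a$ for $a \in \ZZ$ with $\zeta_a / \zeta_{a + 1} = z_a$, and let $u^l$ be the row with entries $u^l_a = q^{-d^l_a} \zeta_a$. Define
\[
f(y, z) = \sum_d \prod_{l = 1}^n \psi(u^l, u^{l + 1}) \, y_l^{|d^l|}, \qquad \varphi(y, z) = \frac{f(y, z)}{f(y, 0)}.
\]
These are power series in $y$ whose coefficients are rational in $z$ and regular at $z = 0$. The $q$-binomial theorem gives $f(y, 0) = \prod_{\alpha \in R} (t y^\alpha; q)/(y^\alpha; q)$.

We encode a dominant integral weight $\lambda$ of level $K$ by integers $(\lambda_a)_{a \in \ZZ}$ with $\lambda_a - \lambda_{a + 1} = (\lambda, \alpha_a)$. A periodic pattern is \emph{subordinate} to $\lambda$ if the rows $\mu^l_a = \lambda_a - d^l_a$ interlace, that is, if $\mu^{l + 1}_a \geq \mu^l_a \geq \mu^{l + 1}_{a + 1}$. These are the affine Gelfand-Tsetlin patterns of \cite{FFNR}. Set
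\[
\PP_\lambda(y; q, t) = \sum_{d \text{ subordinate to } \lambda} \ \prod_{l = 1}^n \psi_{\mu^{l + 1} / \mu^l}(q, t) \, y_l^{|d^l|}.
\]

\subsection{Statement of the main results}

Write $\Exp[F] = \exp \sum_{r \geq 1} \frac{1}{r} F(q^r, t^r, y^r, z^r)$, and define
\[
\eta(q, t) = \frac{(1 - t)(1 - q/t)}{1 - q}, \qquad C(p, \kappa) = \Exp\left[- \eta(q^n, t^n) \frac{p \kappa}{(1 - p)(1 - \kappa)}\right].
\]
For integral $m$ we have $\eta(q, t) = \sum_{j = 1}^m (q^j - q^{-j})$, so that $C(p, \kappa) = \prod_{j = 1}^m (q^{nj} p \kappa; p, \kappa)/(q^{-nj} p \kappa; p, \kappa)$.

\begin{theorem} \label{thm:verma}
For all $n \geq 2$ and for integral or generic $m$, the trace on a generic Verma module is
\[
\Psi(y, z) = \frac{C(p, \kappa)}{\dd(y)} \, \varphi(y, z).
\]
\end{theorem}

\begin{theorem}[Affine branching rule] \label{thm:branch}
For integral $m$ and dominant integral $\lambda$ of level $K$, we have
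\[
\chi_\lambda = (p; p) \, C(p, q^K t^n) \prod_{\alpha \in R} \prod_{j = 1}^m (1 - q^j y^\alpha) \cdot \PP_\lambda(y; q, t).
\]
\end{theorem}

At $y_0 = 0$ only ordinary Gelfand-Tsetlin patterns survive, and Theorem \ref{thm:branch} becomes the formula for the finite trace obtained in \cite[Section 5]{Sun1}. The case $\lambda = 0$ gives the affine denominator conjecture of \cite{RSV}.

\begin{corr} \label{corr:denom}
For integral $m$ we have
\[
\chi_0 = \prod_{j = 1}^m \frac{(q^j p; p)}{(q^{nj} p; p)} \prod_{\alpha > 0} \prod_{j = 1}^m (1 - q^j y^\alpha)^{\mult(\alpha)} \qquad \text{and} \qquad J_\lambda = (p; p) \frac{C(p, q^K t^n)}{C(p, t^n)} \, \PP_\lambda(y; q, t).
\]
\end{corr}

The next two results are the duality conjectures of \cite{Shi} and the affine evaluation conjecture of \cite{RSV}.

\begin{theorem} \label{thm:dual}
In $\QQ(q, t)[[y, z]]$, the series $\varphi$ is invariant under $y \leftrightarrow z$ and under $t \mapsto q/t$.
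\end{theorem}

\begin{theorem} \label{thm:eval}
Let $m$ be integral. The series $J_\lambda$ is invariant under $q \mapsto q^{-1}$. For $0 < |q| < 1$ it converges when all $|y_i| < 1$, and with $\kappa = q^K t^n$ its value at $y_0 = \cdots = y_{n - 1} = t$ is
\[
\prod_{j = 1}^m \frac{(q^j \kappa; \kappa) \, (q^{nj} t^n; t^n)}{(q^{nj} \kappa; \kappa) \, (q^j t^n; t^n)} \prod_{\alpha > 0} \prod_{j = 0}^m \left(\frac{1 - q^{(\alpha, \lambda + k \rho) + j}}{1 - q^{(\alpha, k\rho) + j}}\right)^{\mult(\alpha)}.
\]
\end{theorem}

Finally, we prove the non-stationary eigenvalue equation conjectured in \cite[Section 4]{LNS}. Let $x = (x_i)$ be a third set of variables, let $[x^\gamma]$ denote a Taylor coefficient, and put $\ww(x) = \Exp[\eta(q, t) \sum_{\alpha \in R} x^\alpha]$.

\begin{theorem} \label{thm:heat}
In $\QQ(q, t)[[y, z]]$ we have
\[
\varphi(y, z) = \sum_{\gamma \in Q_+} q^{-(\gamma, \gamma)/2} \, y^\gamma z^\gamma \, [x^\gamma] \Big(\ww(x) \varphi(y, x) \varphi(x, z)\Big).
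\]
\end{theorem}

\begin{remark}
The parameter $q$ of \cite{RSV} is our $v$. Their evaluation conjecture is stated for $|v| > 1$ and is Theorem \ref{thm:eval} with $q$ inverted. Next, reversing each Pochhammer symbol in (\ref{eq:psi}) turns $f$ into the series $f_{n, \infty}(x | s | q, t)$ of \cite{LNS}, with $\theta_{a, l + 1} = d^l_a - d^{l + 1}_a$, $y_i = x_{i + 1}/x_i$, and $z_i = s_i / s_{i + 1}$. By \cite[Theorem 3.2]{LNS} this is Shiraishi's function. Since $\psi$ is unchanged when $q, t, u, u'$ are all inverted,
\begin{equation} \label{eq:invert}
f(y, z; q, t) = f(y, z^{-1}; q^{-1}, t^{-1}).
\end{equation}
So $f$ also equals $f_{n, \infty}(x | s | q^{-1}, t^{-1})$ with $z_i = s_{i + 1}/s_i$. In this second dictionary $\varphi$ is the series $\varphi_{n, \infty}$ of \cite{LNS}, and Theorem \ref{thm:heat}, multiplied by $f(y, 0)$, says that $f$ is an eigenfunction of their operator $\mathcal{T}$.
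\end{remark}

\subsection{Connections to earlier and recent work}

To our knowledge, the closest results are the following.

\begin{itemize}
\item The denominator $\chi_0$ was found in \cite{EK2} up to an undetermined series in $p$. For $n = k = 2$, Sun gave an integral formula for $\Psi$ in \cite{Sun2}, on which the proofs in \cite{RSV} are based. He also proved a symmetry identity for affine traces in \cite{Sun3}. We reprove that symmetry in Proposition \ref{prop:pairing} because we need the explicit formula behind it.

\item In the differential limit, Negu\c{t} related affine Laumon spaces to traces of intertwiners in \cite{Neg}. The finite rank analogues of Theorems \ref{thm:dual} and \ref{thm:heat} are due to Noumi-Shiraishi \cite{NS} and Langmann-Noumi-Shiraishi \cite{LNS}, respectively.

\item Di Francesco and Kedem \cite{DK} recently proved the non-stationary difference equation conjectured in \cite{Shi} for the limit $t \to 0$. Shakirov \cite{Sha} proposed an elliptic Cherednik-Macdonald-Mehta identity for $n = 2$, similar in shape to Theorem \ref{thm:heat}, and proved it to first order in $p$.

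\item Koroteev \cite{Kor} treats the stationary limit $\kappa \to 1$ and its relation to the elliptic Ruijsenaars operators, also by a comparison along each simple root. We do not consider that limit.
\end{itemize}

\subsection{Outline of method and organization}

Unlike \cite{Sun1}, we do not compute individual matrix elements of the intertwiner, and we take the finite rank identity as an input. We show that both sides of Theorem \ref{thm:verma} satisfy three conditions for each simple root. One is the dynamical Weyl group symmetry of \cite{EV}, and the other two are the Baker-Akhiezer conditions of \cite{ES, Cha}. A minimal height argument, as in Kac's proof of the character formula, shows that these conditions determine a series up to a function of $p$ and $\kappa$. We find this function in a limit in which only the imaginary root vectors contribute.

Section 2 contains the facts on traces that we need. Section 3 gives the characterization and verifies it for both sides. Section 4 proves the branching rule, and Section 5 proves Theorems \ref{thm:dual}--\ref{thm:heat}. The computation of the limit is deferred to Section 6.

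\section{Traces of intertwiners}

\subsection{Notations}

The simple reflections and the root lattice act on variables by $(s_i y)^\beta = y^{s_i \beta}$ and $(y q^\gamma)^\beta = y^\beta q^{(\gamma, \beta)}$. We write $H_\beta$ for the coefficient of $y^\beta$ in a series $H$, and we put $\Xi = \dd(y) \Psi$. For integral $m$, set
\[
\pi(x) = \prod_{j = 1}^m (1 - q^j x), \qquad \bpi(x) = \prod_{j = 1}^m (1 - q^{-j} x), \qquad A(x) = \frac{x^m \bpi(1/x)}{\bpi(x)}.
\]
Then $\bpi(x) = \pi(x/t) = c x^m \pi(1/x)$ with $c = \prod_j (-q^{-j})$, and $1/f(y, 0) = \prod_{\alpha \in R} (1 - y^\alpha) \pi(y^\alpha)$.

The coefficients of $\Psi$, $\varphi$, $C$, and $\ww$ are Laurent polynomials in $v^m$ over $\QQ(v, z)$. For $\Psi$ this holds because $\Phi$ is built from the inverse of the Shapovalov form and the action on $W$. An identity among these series therefore holds for generic $m$ once it holds for all integral $m$.

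\subsection{A symmetric formula for the trace}

Let $U^-$ be the subalgebra generated by the $F_i$, graded by $|F_i| = \alpha_i$. For $b \in U^-$ write $\Delta(b) = \sum b' \otimes K_{|b'|}^{-1} b''$. By \cite[Chapter 1]{Lus}, $U^-$ has a non-degenerate graded symmetric form with $(1, 1) = (F_i, F_i) = 1$ and $(a_1 a_2, b) = \sum (a_1, b')(a_2, b'')$. The anti-automorphism $\sigma$ fixing each $F_i$ is an isometry, and it replaces $\sum b' \otimes b''$ by $\sum \sigma b'' \otimes \sigma b'$. Define scalars by $b w_\gamma = \langle b \rangle_\gamma w_{\gamma - |b|}$, and let
\[
\nu_\gamma = \prod_i \frac{[m + \gamma_i - \gamma_{i - 1}]!}{[m]!}, \qquad g(\gamma) = (v - v^{-1})^{\hgt \gamma} v^{-(\gamma, \gamma)} \nu_\gamma^{-1},
\]
where each ratio of factorials is read as a finite product. The recursion below is a form of the equation of \cite{ABRR}.

\begin{prop} \label{prop:pairing}
There is a unique linear functional $\xi_y$ on $U^-$ with $\xi_y(1) = 1$ and
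\begin{equation} \label{eq:rec}
\xi_y(ab) = y^{|b|} \sum v^{-(|b'|, |b' a|)} \langle b'' \rangle_{|ab|} \, \xi_y(b' a).
\end{equation}
Write $\Phi v_\mu = \sum_\gamma \phi_\gamma v_\mu \otimes w_\gamma$ with $\phi_\gamma \in U^-$. Then $(\phi_\gamma, b) = g(\gamma) \xi_z(\sigma b)$ for $|b| = \gamma$, and
\begin{equation} \label{eq:pairing}
\Xi(y, z) = \sum_\gamma \xi_y(\phi_\gamma) = \sum_b g(|b|) \, \xi_y(b) \, \xi_z(\sigma b^*),
\end{equation}
where $\{b\}$ and $\{b^*\}$ are dual homogeneous bases. In particular, $\Xi(y, z) = \Xi(z, y)$.
\end{prop}
\begin{proof}
Taking $a = 1$ in (\ref{eq:rec}) expresses $(1 - v^{-(|b|, |b|)} y^{|b|}) \xi_y(b)$ through values in lower degree. This gives uniqueness, and it shows that $\xi_y(b)$ is a rational function divisible by $y^{|b|}$.

For existence, let $T(a \otimes w_{|a|})$ be the graded trace, with weight $y^\beta$ in degree $\beta$, of the operator on $U^-$ sending $u$ to the $w_0$-component of $\Delta(u)(a \otimes w_{|a|})$. Then $T(1 \otimes w_0) = 1/\dd$. Moving right multiplication by $b$ around the trace gives
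\[
T(ab \otimes w_{|ab|}) = y^{|b|} T\big(\Delta(b)(a \otimes w_{|ab|})\big).
\]
So $\xi_y(a) = \dd \cdot T(a \otimes w_{|a|})$ satisfies (\ref{eq:rec}). Since $\Phi(u v_\mu) = \Delta(u) \Phi v_\mu$, we also obtain $\Xi = \sum_\gamma \xi_y(\phi_\gamma)$.

As $\Delta$ is multiplicative, (\ref{eq:rec}) is equivalent to its case $b = F_i$. For $|a| = \gamma$ this reads
\begin{equation} \label{eq:rec1}
\xi_y(a F_i) = y_i \Big(v^{-(\alpha_i, \gamma) - 2} \xi_y(F_i a) + [m + 1 + \gamma_i - \gamma_{i - 1}] \xi_y(a)\Big).
\end{equation}
On the other hand, let $|a| = \gamma + \alpha_i$ and $E_i a v_\mu = \tilde{a} v_\mu$. Commuting $E_i$ through a word in the $F_j$ gives
\[
(v - v^{-1}) (\tilde{a}, b) = v^{(\alpha_i, \mu)} (a, b F_i) - v^{(\alpha_i, \gamma - \mu)} (a, F_i b).
\]
The condition $\Delta(E_i) \Phi v_\mu = 0$ is therefore
\[
(\phi_{\gamma + \alpha_i}, F_i b) = z_i v^{-(\alpha_i, \gamma) - 2} \Big((\phi_{\gamma + \alpha_i}, b F_i) + (v - v^{-1}) v^{-(\alpha_i, \gamma)} [m + \gamma_{i + 1} - \gamma_i] (\phi_\gamma, b)\Big).
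\]
The substitution $(\phi_\gamma, b) = g(\gamma) \xi_z(\sigma b)$ turns this into (\ref{eq:rec1}) with $z$ in place of $y$. This proves (\ref{eq:pairing}). The symmetry follows because $\{\sigma b^*\}$ and $\{\sigma b\}$ are also dual bases.
\end{proof}

For integral $m$, we have $g(\gamma) = 0$ unless $w_\gamma \in \Wf$, and (\ref{eq:rec}) closes on these degrees. So the normalized intertwiner $M_\mu \to M_\mu \hotimes \Wf$ exists, is unique, and is regular in $z$ provided that
\begin{equation} \label{eq:regular}
z^\gamma \neq v^{(\gamma, \gamma)} \text{ for all non-zero $\gamma \in Q_+$ with $w_\gamma \in \Wf$}.
\end{equation}

\subsection{The Casimir equation}

Let $\Gamma$ be the operator $y^\beta \mapsto v^{-(\beta, \beta)} z^\beta y^\beta$. Call an operator \emph{triangular} if it has the form
\[
y^\beta \mapsto \sum_{\gamma \in Q_+} D_\gamma(z q^{-\beta}) \, y^{\beta + \gamma},
\]
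where $D_0 = 1$ and each $D_\gamma$ is a Laurent polynomial in the $z_i^{1/2}$ and $v^m$ over $\QQ(v)$. Triangular operators form a group normalized by $\Gamma$. The next statement uses the radial part construction of \cite{EK1}.

\begin{prop} \label{prop:casimir}
There is a triangular operator $\cD$ such that $\cD \Gamma \Tr \Phi = \Tr \Phi$ for every intertwiner $\Phi: X \to X \hotimes W$ on a highest weight module $X$.
\end{prop}
\begin{proof}
For homogeneous $a \in U$, let $\tr(a) = \sum_\beta y^\beta \Tr|_{X[\beta]}(\Phi_\gamma a)$, where $\gamma$ is the weight of $a$. The intertwining property and cyclicity give
\[
\tr(a E_i) = y_i \tr(E_i a) + c_1 y_i \tr(a K_i), \qquad \tr(F_i a) = c_2 y_i \tr(a F_i) + c_3 \tr(a),
\]
where $c_1, c_2, c_3 \in \QQ(v)[v^{\pm m}]$ depend only on $i$ and the weight of $a$. Moreover $K_i$ acts on $X[\beta]$ by $v^{-1} (z q^{-\beta})_i^{1/2}$. Write $a$ with the $F_j$ on the left and the $E_j$ on the right. Apply the first rule if some $E_j$ is present and the second otherwise, and then reorder. Each step gains a factor $y_i$ or shortens the word, and it removes at most one $E_j$ for each factor $y_i$ gained. Hence $\tr(a) = D_a \Tr \Phi$ for an operator $D_a$ of the displayed shape which is independent of $X$. Its terms have height at least the number of $E_j$ in $a$.

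Apply this to the quantum Casimir element of \cite[Section 6.1]{Lus}. It equals $1$ plus, for each $\gamma > 0$, a sum of words with $\hgt \gamma$ letters $E_j$ on the right, and it acts on $X[\beta]$ by $v^{(\beta, \beta)} z^{-\beta}$. So $\Gamma^{-1} \Tr \Phi = D \Tr \Phi$ with $D$ triangular, and we take $\cD = \Gamma D \Gamma^{-1}$.
\end{proof}

\subsection{The finite rank case}

Let $\Psi^{(N)}$ be the analogue of $\Psi$ for $\ssl_N$. Let $f^{(N)} = \sum_d \prod_{l < N} \psi(u^l, u^{l + 1}) y_l^{|d^l|}$, where the sum is over arrays $(d^l_a)_{1 \leq a \leq l \leq N}$ with $d^l_a \geq d^{l + 1}_a$ and $d^N_a = 0$.

\begin{prop}[\cite{EK1, Sun1}] \label{prop:finite}
For integral $m$ we have $\Psi^{(N)} = f^{(N)} \prod_{\alpha > 0} \pi(y^\alpha)$.
\end{prop}
\begin{proof}
By \cite[Theorem 1 and Main Lemma]{EK1}, the trace on $L_{\lambda + m \rho}$ is $x^{-\lambda} P_\lambda(x; q, t) \prod_{\alpha > 0} \pi(y^\alpha)$ with $y_a = x_{a + 1}/x_a$. Expand $P_\lambda$ by the branching rule and fix a power of $y$. If all $\lambda_a - \lambda_{a + 1}$ are large, then $L_{\lambda + m\rho}$ agrees with the Verma module to that order, and the inequalities $\mu^l_a \geq \mu^{l + 1}_{a + 1}$ hold automatically. The corresponding values of $z$ are Zariski dense.
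\end{proof}

\section{A characterization by rank one conditions}

In this section $m$ is integral.

\subsection{The case of $\ssl_2$}

Here $y$ and $z$ are single variables. Put $B(y, z) = (1 - y) \bpi(y) \bpi(z) \Psi^{(2)}(y, z)$.

\begin{lemma} \label{lem:rank1}
The series $B$ is a polynomial of degree $m$ in $y$ with $B(0, z) = \bpi(z)$, and
\[
(yz)^m B(1/y, 1/z) = B(y, z), \qquad B(q^j, z) = q^{jm} z^j B(q^{-j}, z) \quad (1 \leq j \leq m).
\]
For an integer $\ell > m$, the normalized intertwiner on the Verma module with $z = q^\ell$ restricts to $A(q^\ell)$ times the normalized intertwiner on its Verma submodule.
\end{lemma}
\begin{proof}
Let $G(X, z) = \pi(X) \bpi(z/X) = \sum_{|j| \leq m} G_j X^j$. By Proposition \ref{prop:finite},
\[
B = \frac{1}{\pi(1)} \prod_{|j| \leq m} (1 - q^j y) \cdot S, \qquad S = \sum_{l \geq 0} G(q^l, z) y^l = \sum_{|j| \leq m} \frac{G_j}{1 - q^j y}.
\]
So $B$ is a polynomial. The expansion of $S$ at $y = \infty$ is $-\sum_{l < 0} G(q^l, z) y^l$. We have $G(q^l, z) = 0$ for $-m \leq l < 0$ and $G(1/tX, 1/z) = z^{-m} G(X, z)$. Hence $S(1/y, 1/z) = -y^{m + 1} z^{-m} S(y, z)$, which gives the first identity and the degree. Next, $G(z/tX, z) = G(X, z)$ gives $G_{-j} = (z/t)^j G_j$. The second identity follows, since $B(q^j, z)/B(q^{-j}, z) = q^{j(2m + 1)} G_{-j}/G_j$.

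The generator of the submodule has negative weight and is killed by $E$. Its image in a finite dimensional module must vanish, so the intertwiner preserves the submodule. From $G(q^\ell X, q^\ell) = q^{\ell m} G(X, q^{-\ell})$ we see that $\Psi^{(2)}(y, q^\ell) - A(q^\ell) y^\ell \Psi^{(2)}(y, q^{-\ell})$ is a polynomial, while $\Psi^{(2)}(y, q^{-\ell})$ is not. The trace on the finite dimensional quotient is a polynomial, so the constant is $A(q^\ell)$.
\end{proof}

\subsection{Admissible series}

Fix $i$. A \emph{layer} of a series or of a graded module is its part supported on one coset of $\ZZ \alpha_i$. For $H \in \QQ(v, z)[[y]]$, put $\widehat{H} = \bpi(y_i) \bpi(z_i) H$. We call $H$ \emph{$i$-admissible} if
\begin{itemize}
\item[(A1)] each layer of $\widehat{H}$ is a polynomial;
\item[(A2)] $(y_i z_i)^m \widehat{H}(s_i y, s_i z) = \widehat{H}(y, z)$;
\item[(A3)] $\widehat{H}(y, z) = q^{jm} z_i^j \widehat{H}(s_i y, z)$ at $y_i = q^j$, for $1 \leq j \leq m$.
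\end{itemize}
We call $H$ \emph{admissible} if it is $i$-admissible for all $i$. These conditions are preserved under multiplication by $\QQ(v, \kappa)[[p]]$. They are also preserved by any $s_i$-invariant series in $y$ with polynomial layers. An example is $\prod G(y^\alpha)$ with $G(0) = 1$, taken over all positive roots other than $\alpha_i$ or over $R \setminus \{\alpha_i\}$.

\begin{prop} \label{prop:unique}
If $H$ and $H'$ are admissible and $H_0 = 1$, then $H'/H \in \QQ(v, \kappa)[[p]]$.
\end{prop}
\begin{proof}
Let $D \neq 0$ be admissible, and let $\beta$ have minimal height with $D_\beta \neq 0$. We claim that $\beta = r \delta$ and $D_\beta \in \QQ(v, \kappa)$. The proposition then follows by repeatedly subtracting such multiples $D_\beta p^r H$ from $H'$.

Fix $i$, and write the layer of $\widehat{D}$ through $\beta$ as $y^\beta (c_0 + \cdots + c_l y_i^l)$ with $c_0 c_l \neq 0$. With $z' = z_i q^{-(\beta, \alpha_i)}$, condition (A3) reads
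\[
\sum_{a = 0}^l c_a \big(q^{ja} - (z')^j q^{j(m - a)}\big) = 0 \qquad (1 \leq j \leq m).
\]
Any $m$ columns of this system are independent, since at $z' = 0$ they form a Vandermonde matrix. Hence $l \geq m$. Comparing the lowest terms in (A2) gives $(\beta, \alpha_i) = m - l \leq 0$. Since $\sum_i (\beta, \alpha_i) = (\beta, \delta) = 0$, we conclude that $\beta = r\delta$ and that $l = m$ for each $i$.

The system now determines the layer from $c_0$, so the layer equals $D_\beta p^r B(y_i, z_i)$. By (A2) and Lemma \ref{lem:rank1}, $D_\beta(s_i z) = D_\beta(z)$. Thus $D_\beta$ is invariant under the affine Weyl group, and in particular under the translations $z \mapsto z \kappa^\gamma$ for $\gamma \in Q$. Over $\QQ(v, \kappa)$, these are Zariski dense in the torus with coordinates $z_1, \ldots, z_{n - 1}$. So $D_\beta$ depends only on $\kappa$.
\end{proof}

\subsection{Admissibility of the trace}

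\begin{prop} \label{prop:trace-adm}
The series $(1 - y_i) \Psi$ is $i$-admissible, so $\Xi$ is admissible. The same holds for $\ssl_N$.
\end{prop}
\begin{proof}
Let $U_i$ be the subalgebra generated by $E_i, F_i, K_i^{\pm 1}$. A layer of $M_\mu$ has a finite filtration by Verma modules for $U_i$, and for generic $\mu$ it is their direct sum. The components $\Phi_{l \alpha_i}$ form a $U_i$-intertwiner from this layer to its tensor product with the irreducible module spanned by the $w_{l \alpha_i}$ with $|l| \leq m$. Each diagonal block is a multiple of the normalized intertwiner for $\ssl_2$. Let $c_\gamma(z)$ be the sum of these multiples over the summands of highest weight $\mu - \gamma$, and put $z_\gamma = z_i q^{-(\gamma, \alpha_i)}$. Then
\[
(1 - y_i) \bpi(y_i) \bpi(z_i) \Psi = \sum_\gamma c_\gamma(z) \frac{\bpi(z_i)}{\bpi(z_\gamma)} \, y^\gamma B(y_i, z_\gamma),
\]
with finitely many terms in each layer. By Lemma \ref{lem:rank1}, each term satisfies (A1) and (A3), and (A2) reduces to
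\begin{equation} \label{eq:dyn}
A(z_i) \, c_{s_i \gamma}(s_i z) = A(z_\gamma) \, c_\gamma(z).
\end{equation}

It suffices to prove (\ref{eq:dyn}) when $z_i = q^\ell$ for a large integer $\ell$ and the other $z_j$ are generic. Both $z$ and $s_i z$ then satisfy (\ref{eq:regular}). The vector $F_i^\ell v_\mu$ generates a Verma submodule $M'$ with parameter $s_i z$, and the layers of $M_\mu / M'$ are finite dimensional. As in Lemma \ref{lem:rank1}, $\Phi$ preserves $M'$. Looking at the top layer, we see that it restricts to $A(z_i)$ times the normalized intertwiner of $M'$.

Fix a layer of $M_\mu$. For $\ell$ large it is a direct sum of Verma modules for $U_i$ with large dominant highest weights. The layer of $M'$ contains their maximal submodules, and it equals their sum by a comparison of characters. A summand of degree $\gamma$ in $M_\mu$ thus gives a summand of degree $s_i \gamma$ in $M'$. By Lemma \ref{lem:rank1}, the corresponding multiple is scaled by $A(z_\gamma)$. This is (\ref{eq:dyn}).
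\end{proof}

\subsection{Admissibility of the sum over patterns}

We first extract from the finite rank case a statement about the sum over one row. Let $N \geq 3$, $\zeta = (\zeta_1, \ldots, \zeta_N)$, and $x = \zeta_{N - 1}/\zeta_N$. For an integer vector $e$, let $\zeta^e$ be the row $(q^{-e_a} \zeta_a)$ of the same length as $e$. For $e \in \ZZ_{\geq 0}^{N - 2}$ and a single variable $y$, define
\[
S_e(y; \zeta) = \sum_c \psi(\zeta^e, \zeta^c) \psi(\zeta^c, \zeta) y^{|c|}, \qquad \widehat{S}_e = (1 - y) \pi(y) \bpi(y) \bpi(x) S_e,
\]
where $c \in \ZZ_{\geq 0}^{N - 1}$ satisfies $c_a \leq e_a$ for $a \leq N - 2$. Let $\zeta^\dagger$ be $\zeta$ with its last two entries exchanged.

\begin{lemma} \label{lem:local}
The series $\widehat{S}_e$ is a polynomial in $y$, and for $1 \leq j \leq m$ we have
\[
y^{m + |e|} x^m \widehat{S}_e(1/y; \zeta^\dagger) = \widehat{S}_e(y; \zeta), \qquad \widehat{S}_e(q^j; \zeta) = q^{j(m + |e|)} x^j \widehat{S}_e(q^{-j}; \zeta).
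\]
\end{lemma}
\begin{proof}
By Propositions \ref{prop:finite} and \ref{prop:trace-adm}, the series $(1 - y_{N - 1}) \pi(y_{N - 1}) f^{(N)}$ is $(N - 1)$-admissible. Grouping arrays by their row $d^{N - 2} = e$ gives
\[
f^{(N)} = \sum_e f_e \cdot y_{N - 2}^{|e|} S_e(y_{N - 1}; \zeta),
\]
where $f_e$ involves only $y_1, \ldots, y_{N - 3}$ and $\zeta_1, \ldots, \zeta_{N - 2}$. So $f_e$ is fixed by $s_{N - 1}$ in both sets of variables. Its lowest term is $\prod_a (y_a \cdots y_{N - 3})^{e_a}$, so the $f_e$ with a given $|e|$ are linearly independent. Hence (A1)--(A3) hold for each $e$ separately, and they are the three claims.
\end{proof}

\begin{prop} \label{prop:sum-adm}
The series $\varphi$ is admissible.
\end{prop}
\begin{proof}
It suffices to show that $(1 - y_i) \pi(y_i) f$ is $i$-admissible. Let $\bar{d}$ denote the rows of a pattern with $l \not\equiv i \pmod n$, and set
\[
e_a = d^{i - 1}_a - d^{i + 1}_a \ \ (a \leq i - 1), \qquad x = \frac{u^{i + 1}_i}{u^{i + 1}_{i + 1}}, \qquad \gamma = \sum_{l = i + 1}^{i + n - 1} |d^l| \alpha_l + \big(|d^{i + 1}| - d^{i + 1}_{i + 1}\big) \alpha_i.
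\]
Then $z_i q^{-(\gamma, \alpha_i)} = x q^{|e|}$. Let $\omega_{\bar{d}} = \prod_{l = i + 1}^{i + n - 2} \psi(u^l, u^{l + 1})$. Summing over row $i$ first, we find that
\begin{equation} \label{eq:row-sum}
(1 - y_i) \pi(y_i) \bpi(y_i) \bpi(z_i) f = \sum_{\bar{d}} \omega_{\bar{d}} \, \frac{\bpi(z_i)}{\bpi(x)} \, y^\gamma \, \widehat{S}_e(y_i; u^{i + 1}).
\end{equation}
Here we truncate the rows far enough to the left, which does not change (\ref{eq:psi}). Each layer has finitely many terms. By Lemma \ref{lem:local}, each term satisfies (A1) and (A3).

For (A2), note that at $t = q^{m + 1}$ formula (\ref{eq:psi}) becomes
\[
\psi(u, u') = \prod_{a \leq b \leq l} \frac{\pi(u'_a / u_b) \, \bpi(u_a / u'_{b + 1})}{\pi(u_a / u_b) \, \bpi(u'_a / u'_{b + 1})}.
\]
Exchange the entries $a$ and $a + 1 \leq l$ in both rows. Only the four factors involving both columns change, and by $\bpi(X) = c X^m \pi(1/X)$ the effect is to multiply $\psi$ by
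\begin{equation} \label{eq:swap}
A(u_a / u_{a + 1}) / A(u'_a / u'_{a + 1}).
\end{equation}

The reflection $z \mapsto s_i z$ exchanges $\zeta_a$ and $\zeta_{a + 1}$ for all $a \equiv i$. Each row of $\bar{d}$ contains both or neither of these two columns, so exchanging them defines an involution $\iota$ on the set of $\bar{d}$. It preserves $|e|$ and sends $\gamma$ to $s_i \gamma - |e| \alpha_i$. The rows $u^l$ attached to $(\iota \bar{d}, s_i z)$ are those attached to $(\bar{d}, z)$ with the columns exchanged.

Apply (\ref{eq:swap}) to all of these exchanges in $\omega_{\bar{d}} S_e$, except for that of the last two entries of $u^{i + 1}$ inside $S_e$. Let $x^l_a = u^l_a / u^l_{a + 1}$. By periodicity the total factor telescopes to
\[
\prod_{a \leq i, \ a \equiv i} \frac{A(x^{i + 1}_a)}{A(x^{i + 1}_{a - n})} = \frac{A(x)}{A(z_i)}.
\]
So the term of (\ref{eq:row-sum}) for $\iota \bar{d}$, evaluated at $(s_i y, s_i z)$ and multiplied by $(y_i z_i)^m$, equals
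\[
\omega_{\bar{d}} \, \frac{A(x)}{A(z_i)} \, \frac{z_i^m \bpi(1/z_i)}{\bpi(1/x)} \, y^\gamma y_i^{m + |e|} \, \widehat{S}_e\big(1/y_i; (u^{i + 1})^\dagger\big).
\]
By Lemma \ref{lem:local} and the definition of $A$, this is the term for $\bar{d}$.
\end{proof}

\section{Proving the affine branching rule}

\subsection{Verma modules}

Let $\succ$ be a total order on the group $Q / \ZZ \delta$. It defines a valuation on $\QQ(v, z)$ which is trivial on $\QQ(v, \kappa)$ and takes the value $\gamma$ on $z^\gamma$. Write $\lim$ for the residue map to $\QQ(v, \kappa)$, applied to each coefficient of a series in $y$. Thus $\kappa$ stays fixed, and $z^\gamma \to 0$ for $\gamma \succ 0$. Let $\CT$ extract the terms $y^{r\delta}$ of a series. The following is proved in Section \ref{sec:limit}.

\begin{prop} \label{prop:limit}
Let $m$ be integral, and put $\Pi = p \kappa / (1 - p)(1 - \kappa)$.
\begin{itemize}
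\item[(a)] For every order, $\CT \log \lim \varphi = \log \Exp[n \eta(q, t) \Pi]$.
\item[(b)] For a suitable order, $\CT \log \lim \Xi = \log \Exp[(n \eta(q, t) - \eta(q^n, t^n)) \Pi]$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:verma}]
We may assume that $m$ is integral. By Propositions \ref{prop:unique}, \ref{prop:trace-adm}, and \ref{prop:sum-adm}, the ratio $\Xi/\varphi$ lies in $\QQ(v, \kappa)[[p]]$. Its logarithm is therefore unchanged by $\lim$ and $\CT$, and Proposition \ref{prop:limit} gives $\Xi / \varphi = C$.
\end{proof}

\subsection{Integrable modules}

\begin{proof}[Proof of Theorem \ref{thm:branch}]
First keep $m$ generic and specialize $\zeta_a = q^{\lambda_a} t^{-a}$, so that $z^\alpha = q^{(\lambda, \alpha)} t^{\hgt \alpha}$. No denominator in (\ref{eq:psi}) vanishes. Suppose that a pattern is not subordinate to $\lambda$, so that $\mu^l_a < \mu^{l + 1}_{a + 1}$ for some $a$ and $l$. Take $l$ maximal for this $a$. Then $\mu^{l + 1}_a \geq \mu^{l + 2}_{a + 1} \geq \mu^{l + 1}_{a + 1} > \mu^l_a$, so the factor $(q u^l_a / t u^{l + 1}_{a + 1}; q)_{\theta_a}$ vanishes. Hence $f$ specializes to $\PP_\lambda$.

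The denominators in $\PP_\lambda$ are products of factors $1 - q^a t^b$ with $a, b \geq 0$ not both zero, so we may now specialize $m$ to an integer. By Theorem \ref{thm:verma}, the two specializations turn $\Psi$ into the right side of Theorem \ref{thm:branch}, which we call $\chi'_\lambda$. By Proposition \ref{prop:casimir}, both $\chi_\lambda$ and $\chi_\lambda'$ are fixed by $\cD \Gamma$ at $z^\alpha = q^{(\lambda + k \rho, \alpha)}$. Suppose that they differ, and let $y^\beta$ be a term of minimal height in the difference. Then $\beta \neq 0$ and
\begin{equation} \label{eq:cas}
2 (\beta, \lambda + k \rho) = (\beta, \beta).
\end{equation}

Let $G = \prod_{\alpha \in R} \pi(y^\alpha)$. We claim that $e^\lambda \chi_\lambda / G$ and $e^\lambda \chi'_\lambda / G$ are invariant under each $s_i$. For the first, decompose each layer of $L_{\lambda + m \rho}$ into irreducible $U_i$-modules. By the case $n = 2$ of \cite{EK1}, each contributes to $e^\lambda \chi_\lambda$ a multiple of $\pi(y_i)$ times an $s_i$-invariant polynomial, and $G/\pi(y_i)$ is $s_i$-invariant. For the second, sum over row $i$ in $\PP_\lambda$. After truncating the rows and adding a constant to all entries, this sum is the skew Macdonald polynomial $P_{\mu^{i + 1}/\mu^{i - 1}}$ in two variables with ratio $y_i$, which is symmetric by \cite[VI.7]{Mac}.

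By minimality of $\beta$, the claim shows that $\lambda - \beta$ is dominant. Then
\[
2 (\beta, \lambda + k \rho) - (\beta, \beta) = (\beta, \lambda + k\rho) + (\beta, \lambda - \beta + k \rho) > 0,
\]
which contradicts (\ref{eq:cas}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corr:denom}]
For $\lambda = 0$, interlacing gives $d^l_a \leq d^{l + 1}_{a + 1}$, and periodicity forces equality. So $d^l_a = \tau_{l - a + 1}$ for a partition $\tau$. Then $t u^{l + 1}_{b + 1} = u^l_b$, and all factors in (\ref{eq:psi}) cancel. Hence
\begin{equation} \label{eq:p0}
\PP_0 = \sum_\tau p^{|\tau|} = 1/(p; p)
\end{equation}
for all $q$ and $t$. The corollary follows from Theorem \ref{thm:branch} and
\begin{equation} \label{eq:c0}
C(p, t^n) = \Exp\left[\frac{p}{1 - p} \cdot \frac{q^n - t^n}{1 - q^n}\right] = \prod_{j = 1}^m \frac{1}{(q^{nj} p; p)}. \qedhere
\end{equation}
\end{proof}

\section{Dualities, evaluation, and the eigenvalue equation}

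\subsection{Bispectral and Poincar\'e duality}

\begin{proof}[Proof of Theorem \ref{thm:dual}]
The series $\Xi$ is symmetric in $y$ and $z$ by Proposition \ref{prop:pairing}, and so is $C$. Hence so is $\varphi = \Xi/C$.

Let $\epsilon$ be the diagram automorphism $i \mapsto -i$. For integral $m$, the series $\varphi(\epsilon y, \epsilon z)$ is admissible, so it is a multiple of $\varphi$ by Proposition \ref{prop:unique}. The multiple is $1$ by Proposition \ref{prop:limit}(a), applied to an order and to its image under $\epsilon$. So $\varphi$ and $\Xi$ are $\epsilon$-invariant, also for generic $m$.

Now let $m$ be generic. Replace $m$ by $-m - 1$ in $W$, which replaces $t$ by $q/t$, and twist by $\epsilon$. The coefficients of $E_i$ and $F_i$ become $-[m + 1 + \gamma_i - \gamma_{i - 1}]$ and $-[m + 1 + \gamma_{i + 1} - \gamma_i]$. These are the coefficients of $W$ in the basis $(-1)^{\hgt \gamma} w_\gamma / \nu_\gamma$. Hence $\Xi(y, z; q/t) = \Xi(\epsilon y, \epsilon z; t) = \Xi(y, z; t)$. Since $C$ is invariant under $t \mapsto q/t$, so is $\varphi$.
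\end{proof}

\subsection{The evaluation formula}

We first prove a formula in which $t$ is arbitrary.

\begin{prop} \label{prop:eval}
The series $\PP_\lambda$ converges absolutely and locally uniformly for $|q|, |t|, |y_i| < 1$. With $z^\alpha = q^{(\lambda, \alpha)} t^{\hgt \alpha}$, its value at $y_0 = \cdots = y_{n - 1} = t$ is
\[
\frac{1}{(\kappa; \kappa)} \prod_{\alpha \in R} \frac{(z^\alpha; q) \, (t^{\hgt \alpha + 1}; q)}{(t z^\alpha; q) \, (t^{\hgt \alpha}; q)}.
\]
\end{prop}
\begin{proof}
Consider a subordinate pattern of total degree $M$, and fix $l$ and $a$ with $d^l_a > d^{l + 1}_a$. In (\ref{eq:psi}), each of the four products over $b$ consists of factors $1 - q^i t^j$ for distinct non-zero pairs $(i, j) \in \ZZ_{\geq 0}^2$. So each is bounded above and below by positive constants, locally uniformly in $q$ and $t$. The pattern is an $n$-tuple of partitions of total size $M$, so up to periodicity there are $O(\sqrt{M})$ such $(l, a)$. Thus both the weight of a pattern and the number of patterns are $e^{O(\sqrt{M})}$, which gives convergence.

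It now suffices to prove the formula in $\QQ(q)[[t]]$. Write $\varphi = \sum \varphi_{\beta \gamma} y^\beta z^\gamma$. In (\ref{eq:psi}) the denominators are free of $t$, and each $t^{-1}$ multiplies a non-constant monomial in $z$. So the order of $\varphi_{\beta\gamma}$ in $t$ is at least $-\min(\hgt \gamma, M_\beta)$ for some $M_\beta$ independent of $\gamma$. The double series therefore converges $t$-adically at $y_i = t$ and $z_i = q^{(\lambda, \alpha_i)} t$. Summing first over $\gamma$ gives $\PP_\lambda(y)/f(y, 0)$, as in the proof of Theorem \ref{thm:branch}. By Theorem \ref{thm:dual}, summing first over $\beta$ gives $\PP_0(z)/f(z, 0)$. We conclude by (\ref{eq:p0}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eval}]
We use the formula for $J_\lambda$ in Corollary \ref{corr:denom}. Inverting $q$ and $t$ preserves $\PP_\lambda$. It changes the signs of both $\eta(q^n, t^n)$ and $\frac{\kappa}{1 - \kappa} - \frac{t^n}{1 - t^n}$, so it also preserves $C(p, \kappa)/C(p, t^n)$. For $0 < |q| < 1$ we have $|q^{-nj} \kappa| < 1$ for $j \leq m$, so this ratio is holomorphic for $|p| < 1$. Convergence then follows from Proposition \ref{prop:eval}. At $p = t^n$, the symmetry of $C$ and (\ref{eq:c0}) give
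\[
\frac{C(t^n, \kappa)}{C(t^n, t^n)} = \prod_{j = 1}^m \frac{(q^{nj} t^n; t^n)}{(q^{nj} \kappa; \kappa)}.
\]
Multiply by $(t^n; t^n)$ and by the value in Proposition \ref{prop:eval}. Separating one copy of each $r\delta$ from $R$ gives the stated product.
\end{proof}

\subsection{The non-stationary equation}

The cancellation of residues below is a formal version of the argument of Chalykh and Etingof in \cite{CE}.

\begin{proof}[Proof of Theorem \ref{thm:heat}]
We may assume that $m$ is integral, so that $\ww(x) = \prod_{\alpha \in R} \bpi(x^\alpha)/\pi(x^\alpha)$. Let $\varphi'$ be the right side of the theorem. It is a series in $y$ whose coefficients are rational in $z$. Let $\cG$ be the map $x^\gamma \mapsto v^{-(\gamma, \gamma)} y^\gamma z^\gamma$, extended linearly over series in $y$ and $z$. It satisfies
\begin{equation} \label{eq:gauss}
\cG\big(x_i^j F(x)\big) = q^{-j^2} (y_i z_i)^j \, \cG\big(F(x q^{-j \alpha_i})\big).
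\end{equation}

\emph{Step 1: $\varphi'$ is admissible.} Fix $i$, and expand the coefficients of our series in the $z_l$ with $l \neq i$, over the field of rational functions of $z_i$. This expansion is injective and commutes with $s_i$. By (A1) and Theorem \ref{thm:dual}, $\widehat{\varphi}$ is then a power series in the $y_l, z_l$ with $l \neq i$ whose coefficients are polynomials in $y_i$ and $z_i$. It satisfies (A3) in both sets of variables. We have $\widehat{\varphi}' = \cG(Y/\Lambda(x_i))$, where
\[
Y = \widehat{\varphi}(y, x) \widehat{\varphi}(x, z) \prod_{\alpha \in R \setminus \{\alpha_i\}} \frac{\bpi(x^\alpha)}{\pi(x^\alpha)}, \qquad \Lambda(X) = \pi(X) \bpi(X) = X^{2m} \Lambda(1/X),
\]
and $1/\Lambda$ is expanded at $x_i = 0$.

We claim that expanding $1/\Lambda$ at $x_i = \infty$ gives the same result. The two expansions of $Y/\Lambda$ differ by $\sum_{0 < |j| \leq m} D_j$, where
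\[
D_j(x) = \varepsilon_j Y \sum_{l \in \ZZ} (q^{-j} x_i)^l, \qquad \varepsilon_j = \left.\frac{1 - q^{-j} X}{\Lambda(X)}\right|_{X = q^j}.
\]
The symmetry of $\Lambda$ gives $\varepsilon_{-j} = -q^{2jm} \varepsilon_j$. At $x_i = q^j$ we have $s_i x = x q^{-j \alpha_i}$, and two applications of (A3) give $Y(x) = q^{2jm} (y_i z_i)^j Y(x q^{-j \alpha_i})$ there. Hence $D_j(x) = -(y_i z_i)^j D_{-j}(x q^{-j\alpha_i})$. By (\ref{eq:gauss}),
\[
\cG(D_j) = -q^{j^2} \cG(x_i^j D_{-j}) = -\cG(D_{-j}),
\]
which proves the claim.

By (A2), reflecting $x$, $y$, and $z$ together multiplies $Y/\Lambda$ by $(y_i z_i)^{-m}$. This reflection commutes with $\cG$ and exchanges the two expansions. The claim therefore shows that $\widehat{\varphi}'$ has coefficients polynomial in $y_i$ and $z_i$ and satisfies (A2). Its support in $y$ then lies in $Q_+ \cap (s_i Q_+ + m \alpha_i)$, which gives (A1). Finally, at $y_i = q^j$ we have $\widehat{\varphi}(y, x) = q^{jm} x_i^j \widehat{\varphi}(s_i y, x)$ and $s_i y = y q^{-j \alpha_i}$. Together with (\ref{eq:gauss}), this gives (A3).

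By Proposition \ref{prop:unique}, we conclude that $\varphi' = C' \varphi$ with $C' = \sum_r C'_r(\kappa) p^r$ and $C_0' = 1$. Both $\varphi$ and $\varphi'$ are symmetric power series in $y$ and $z$. So $C'$ is a symmetric power series in $p$ and $\kappa$.

\emph{Step 2: each $C_r'$ is a polynomial.} By definition,
\[
\varphi' = \sum_\beta y^\beta \, \Gamma\big(\ww(y) \varphi_\beta(y) \, \varphi\big),
\]
so $\varphi' = \cD_2 \Gamma \varphi$ with $\cD_2$ triangular. Next substitute $\Psi = C \varphi / \dd$ in Proposition \ref{prop:casimir}. We have $\Gamma C(p, \kappa) = C(p\kappa, \kappa) \Gamma$, and
\[
\frac{C(p \kappa, \kappa)}{C(p, \kappa)} = \Exp\left[\eta(q^n, t^n) \frac{p \kappa}{(1 - p)(1 - p\kappa)}\right]
\]
has coefficients polynomial in $\kappa$. Hence $\varphi = \cD_1 \Gamma \varphi$ with $\cD_1$ triangular, and $\cD_2 \cD_1^{-1} \varphi = C' \varphi$. Since $z$ is generic and $\varphi_0 = 1$, induction on height shows that the coefficients of $\cD_2 \cD_1^{-1}$ are those of $C'$. So $C_r'$ is a Laurent polynomial, and it is regular at $\kappa = 0$.

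\emph{Step 3: $C' = 1$.} Put $z_i = T$ and $y_i = \tilde{y}_i / T$ for all $i$, and let $T \to \infty$ in each coefficient of $\tilde{y}$. By (\ref{eq:invert}) and the formula for $f(y, 0)$, we have $\varphi(x, z) \to 1/\ww(x)$. In particular the $\varphi_\beta(z)$ stay bounded, so $\varphi(y, z) \to 1$. Also $\varphi(y, x) \to 1$, so $\varphi' \to 1$. Hence $\kappa^{-r} C_r'(\kappa) \to 0$ for $r \geq 1$. Every non-constant monomial $p^r \kappa^l$ of $C'$ thus has $l < r$, and by symmetry it also has $r < l$. So $C' = 1$.
\end{proof}

\section{Computing the normalization factor} \label{sec:limit}

In this section $m$ is integral, and we prove Proposition \ref{prop:limit}.

\subsection{The limit of the sum over patterns}

We use the $(q, t)$-analogue of the Nekrasov-Okounkov formula. Below, $a(\square)$ and $l(\square)$ are the arm and leg lengths of a box in a partition $\tau$.

\begin{theorem}[\cite{RW, CRV}] \label{thm:no}
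We have
\[
\sum_\tau p^{|\tau|} \prod_{\square \in \tau} \frac{(1 - t q^{a(\square)} \kappa^{l(\square)})(1 - t^{-1} q^{a(\square) + 1} \kappa^{l(\square) + 1})}{(1 - q^{a(\square) + 1} \kappa^{l(\square)})(1 - q^{a(\square)} \kappa^{l(\square) + 1})} = \Exp\left[\frac{p}{1 - p} \cdot \frac{(1 - t)(1 - q \kappa/t)}{(1 - q)(1 - \kappa)}\right].
\]
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:limit}(a)]
By periodicity, we may index the factors in the weight of a pattern by $1 \leq a \leq n$ and $l \geq a$. Put $\theta = d^l_a - d^{l + 1}_a$. The pair $(a, l)$ contributes the monomial $(y_a \cdots y_l)^\theta$.

Let $b \not\equiv a$. The ratio in (\ref{eq:psi}) containing $u_a/u_b$ tends to $1$ or $(t/q)^\theta$, according as $\zeta_a / \zeta_b$ tends to $0$ or $\infty$. The ratio containing $u_a / u'_b$ tends to $1$ or $(q/t)^\theta$ in the same cases. These limits cancel in pairs, except when $b = l + 1$. The ratios with $b \equiv a$ depend only on $\kappa$ and on the partition $(d^a_a, d^{a + 1}_a, \ldots)$. Hence $\lim f = \prod_{a = 1}^n Z_a$, where $Z_a$ is a sum over this one partition.

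The series $Z_a$ is a power series in the independent variables $p$ and $y_a \cdots y_l$ for $a \leq l \leq a + n - 2$. On such series $\CT$ sets the latter variables to zero, so $\CT \log Z_a = \log \CT Z_a$. The terms of $\CT Z_a$ have $\theta = 0$ unless $l + 1 \equiv a$. They carry no uncancelled power of $q/t$, and their partitions have the form $(\tau_1^n, \tau_2^n, \ldots)$. Such a term equals
\[
p^{|\tau|} \prod_{1 \leq j \leq r} \frac{(t q^{\tau_j - \tau_r} \kappa^{r - j}; q)_{\tau_r - \tau_{r + 1}} \, (t^{-1} q^{\tau_j - \tau_r + 1} \kappa^{r - j + 1}; q)_{\tau_r - \tau_{r + 1}}}{(q^{\tau_j - \tau_r + 1} \kappa^{r - j}; q)_{\tau_r - \tau_{r + 1}} \, (q^{\tau_j - \tau_r} \kappa^{r - j + 1}; q)_{\tau_r - \tau_{r + 1}}}.
\]
This is the summand of Theorem \ref{thm:no}, with the factor $(j, r)$ accounting for the boxes of row $j$ with leg length $r - j$. It remains to subtract $\CT \log f(y, 0) = n \log \Exp[\frac{p}{1 - p} \cdot \frac{1 - t}{1 - q}]$ and to note that
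\[
\frac{(1 - t)(1 - q\kappa/t)}{(1 - q)(1 - \kappa)} - \frac{1 - t}{1 - q} = \eta(q, t) \frac{\kappa}{1 - \kappa}. \qedhere
\]
\end{proof}

\subsection{Imaginary root vectors}

Let $b \mapsto b^+$ be the algebra isomorphism with $F_i \mapsto E_i$. Let $\widetilde{C}(v)$ be the inverse of the matrix of size $n - 1$ with $[2]$ on the diagonal and $-1$ next to it. We recall the structure of the affine PBW basis and the imaginary factor of the universal $R$-matrix.

\begin{theorem}[\cite{Bec, Dam, BCP}; see also \cite{FR}] \label{thm:pbw}
Let $h_{j, \pm r}$ for $1 \leq j < n$ and $r \geq 1$ be the Drinfeld generators, multiplied by powers of the central element so that $h_{j, -r} \in U^-$ has degree $r \delta$ and $h_{j, r}$ lies in the span of the $h_{l, -r}^+$. For a suitable order $\succ$, the following hold.
\begin{itemize}
\item[(a)] The $h_{j, -r}$ generate a polynomial algebra $\cB$. For $b = h_{j, -r}$, the sum $\sum b' \otimes b''$ equals $b \otimes 1 + 1 \otimes b$ plus terms with $|b'| \prec 0$.
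\item[(b)] The algebra $U^-$ has a basis of products $b_+ b_0 b_-$. Here $b_0$ is a monomial in $\cB$, and $b_+$ and $b_-$ are ordered monomials in real root vectors of degrees $\succ 0$ and $\prec 0$. Products with different $(b_+, b_-)$ are orthogonal.
\item[(c)] For dual homogeneous bases $\{b\}$ and $\{b^*\}$ of $\cB$,
\[
\sum_b (v - v^{-1})^{\hgt |b|} \, b \otimes (b^*)^+ = \exp\left(\sum_{r \geq 1} \frac{r (v - v^{-1})}{[r]} \sum_{j, l} \widetilde{C}_{jl}(v^r) \, h_{j, -r} \otimes h_{l, r}\right).
\]
\end{itemize}
\end{theorem}

Identifying $w_{\gamma + \delta}$ with $w_\gamma$ turns $\Wf$ into the evaluation module $\Sym^{nm} \CC^n$. Let $\bar{h}_{j, \pm r}$ be the eigenvalue of $h_{j, \pm r}$ on its zero weight vector $w_0$.

\begin{lemma} \label{lem:eigen}
We have
\[
\frac{r(v - v^{-1})}{[r]} \sum_{j, l} \widetilde{C}_{jl}(v^r) \, \bar{h}_{j, -r} \bar{h}_{l, r} = \frac{1}{r} \Big(n \eta(q^r, t^r) - \eta(q^{nr}, t^{nr})\Big).
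\]
\end{lemma}
\begin{proof}
We may assume $m \geq 1$. By the tableau formula for $q$-characters in \cite{FM}, the vector $w_0$ has monomial
\[
\prod_{j = 1}^n \ \prod_{l = (j - 1)m + 1}^{jm} Y_{j, a v^{2l + j - 1}} Y_{j - 1, a v^{2l + j}}^{-1}, \qquad Y_{0, \bullet} = Y_{n, \bullet} = 1,
\]
for some $a$. A factor $Y_{j, b}$ contributes $\frac{[r]}{r} b^{\pm r}$ to $\bar{h}_{j, \pm r}$. So $\bar{h}_{j, \pm r} = \frac{[r]}{r} a^{\pm r} L_j(v^{\pm r})$, where, with $\vartheta = v^{2m + 1}$ and $\eta = \eta(q, t)$,
\[
L_j(v) = \sum_{l = (j - 1)m + 1}^{jm} v^{2l + j - 1} - \sum_{l = jm + 1}^{(j + 1)m} v^{2l + j + 1} = -v \vartheta^j \eta.
\]
The general case is obtained from $r = 1$ by replacing $v$ by $v^r$ and dividing by $r$. For $r = 1$ we have $L_j(v^{-1}) L_l(v) = -\eta^2 \vartheta^{l - j}$. Put $D = [2] - \vartheta - \vartheta^{-1} = -(v - v^{-1}) \eta$. The numbers $X_l = \sum_j \widetilde{C}_{jl} \vartheta^{-j}$ solve $[2] X_l - X_{l - 1} - X_{l + 1} = \vartheta^{-l}$ with $X_0 = X_n = 0$, so
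\[
X_l = \frac{1}{D} \left(\vartheta^{-l} - \frac{[n - l] + \vartheta^{-n} [l]}{[n]}\right).
\]
Since $\sum_{|l| < n} [n - |l|] \vartheta^l = [n] \eta(q^n, t^n)/\eta$, we obtain $\sum_l \vartheta^l X_l = (n - \eta(q^n, t^n)/\eta)/D$. Multiplying by $-(v - v^{-1}) \eta^2$ gives the claim.
\end{proof}

\subsection{Proof of Proposition \ref{prop:limit}(b)}

Use the order of Theorem \ref{thm:pbw}. Let $\cN$ be the space of $b \in U^-$ for which $\sum b' \otimes b''$ has only terms with $|b'| \preceq 0$. It is the orthogonal complement of the right ideal generated by the elements of degree $\succ 0$, so the $b'$ may again be taken in $\cN$. By Theorem \ref{thm:pbw}(a) and (b), the part of $\cN$ with degrees in $\ZZ \delta$ is $\cB$.

By (\ref{eq:rec}) with $a = 1$ and induction on degree, the limit $\xi^\infty = \lim \xi_z$ exists. Then (\ref{eq:rec}) gives $\xi^\infty(ab) = 0$ whenever $|b| \succ 0$. By Proposition \ref{prop:pairing}, it follows that $\lim \phi_\gamma \in \cN$.

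For $b \in \cN$, iterating (\ref{eq:rec}) shows that $\xi_y(b)$ contains only monomials $y^\beta$ with $\beta \preceq 0$, and that $\CT \xi_y(b) = 0$ unless $|b| \in \ZZ \delta$. The operation $\CT$ is multiplicative on such series. So $\CT \log \lim \Xi = \log \CT \lim \Xi$, and by (\ref{eq:pairing})
\begin{equation} \label{eq:ct}
\CT \lim \Xi = \sum_b (v - v^{-1})^{\hgt |b|} \, \CT \xi_y(b) \cdot \xi^\infty(\sigma b^*),
\end{equation}
where the sum is over dual bases of $\cB$.

Now let $b \in \cB$ have degree $r \delta$, and apply (\ref{eq:rec}) with $a = 1$ to $b$ and to $\sigma b$. A term with $|b'| \prec 0$ has $\CT \xi_y(b') = 0$. It also has $|b''| \succ 0$, so that $\xi^\infty(\sigma b'') = 0$. Therefore
\[
\CT \xi_y(b) = p^r \sum \CT \xi_y(b') \langle b'' \rangle_0, \qquad \xi^\infty(\sigma b) = \kappa^r \sum \langle \sigma b' \rangle_0 \, \xi^\infty(\sigma b''),
\]
where only the terms with degrees in $\ZZ\delta$ are kept. By Theorem \ref{thm:pbw}(a), these terms define a coproduct on $\cB$ for which the $h_{j, -r}$ are primitive. The maps $b \mapsto \langle b \rangle_0$ and $b \mapsto \langle \sigma b \rangle_0$ are multiplicative on $\cB$. The unique solutions of the two recursions are thus the algebra homomorphisms
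\[
h_{j, -r} \mapsto \frac{p^r}{1 - p^r} \langle h_{j, -r} \rangle_0 \qquad \text{and} \qquad h_{j, -r} \mapsto \frac{\kappa^r}{1 - \kappa^r} \langle \sigma h_{j, -r} \rangle_0.
\]

Finally, $E_i$ and $F_i$ are adjoint for the form on $\Wf$ in which the $w_\gamma$ are orthogonal with $(w_\gamma, w_\gamma) = \nu_\gamma$. So $\langle \sigma b \rangle_0$ is the eigenvalue of $b^+$ on $w_0$. Substituting Theorem \ref{thm:pbw}(c) and Lemma \ref{lem:eigen} into (\ref{eq:ct}), we obtain
\[
\log \CT \lim \Xi = \sum_{r \geq 1} \frac{1}{r} \cdot \frac{p^r \kappa^r}{(1 - p^r)(1 - \kappa^r)} \Big(n \eta(q^r, t^r) - \eta(q^{nr}, t^{nr})\Big),
\]
as required. \qed

\begin{remark}
The sign in Theorem \ref{thm:pbw}(c) can be checked directly. For $n = 2$, formula (\ref{eq:pairing}) gives
\[
\Xi_\delta = \frac{\eta(q, t)^2 \kappa}{(1 + q)(1 - \kappa)} \left(\frac{1 + z_0}{1 - z_0/q} + \frac{1 + z_1}{1 - z_1/q}\right).
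\]
Its limit is $\frac{1 - q}{1 + q} \eta(q, t)^2 \frac{\kappa}{1 - \kappa} = \big(2 \eta(q, t) - \eta(q^2, t^2)\big) \frac{\kappa}{1 - \kappa}$, in agreement with Proposition \ref{prop:limit}(b).
\end{remark}

\end{document}
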